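# Weak KPZ universality without the gradient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height function of a weakly asymmetric speed-change exclusion process on a ring converges to the Cole–Hopf solution of the KPZ equation. The symmetric rates are arbitrary positive local rates reversible for Bernoulli measures. The perturbation is an arbitrary local function of the critical size $n^{-1/2}$. We assume no gradient condition, attractiveness or duality, and nothing about the invariant measures. The limiting coefficients are given by variational formulas, which proves the second-order Einstein relation of Gonçalves and Jara for non-gradient models.

## 1. The result

Let $\tau_x$ be the shift on functions of $\eta\in\{0,1\}^{\mathbb Z}$, so that $\tau_x\eta_y=\eta_{x+y}$, and put $\tau=\tau_1$. Let $\sigma_x$ exchange $\eta_x$ and $\eta_{x+1}$, and put $\nabla_x=\sigma_x-1$.

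Fix a local function $r>0$ that does not depend on $\eta_0,\eta_1$. Let $b_n\to b$ be arbitrary local functions with a common finite support. Put $\varepsilon=n^{-1/2}$. On $\mathbb Z/n\mathbb Z$, consider the process with generator $n^2L$, where
$$L=S+\varepsilon L_1,\qquad S=\sum_x(\tau_xr)\nabla_x,\qquad L_1=\sum_x(\tau_xb_n)\nabla_x .$$
The number of particles is $N=\rho n+O(\sqrt n)$, with $\rho\in(0,1)$. Let $\nu^N$ be the uniform measure on configurations with $N$ particles. It is in general not invariant.

Let $h_0(t)$ be the net number of jumps from $0$ to $1$. Define the height by $h_x-h_{x-1}=N/n-\eta_x$ and linear interpolation.

Let $\nu_p$ be the Bernoulli measure of density $p$. Put $j=\eta_0-\eta_1$ and $\mathrm dF=\sum_y\nabla_0\tau_yF$. Let $\omega_p$ minimize $\nu_p(r\omega^2)$ over the $L^2(\nu_p)$-closure of $\{j+\mathrm dF:F\text{ local}\}$. Define
$$\chi(p)=p(1-p),\qquad D(p)=\frac{\nu_p(r\omega_p^2)}{2\chi(p)},\qquad J(p)=\nu_p(b\,\omega_p).$$
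Here $D(p)\ge\min r$ is the usual Green–Kubo diffusivity. Write $\chi=\chi(\rho)$, $D=D(\rho)$ and $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem.**

**(a)** *There is $\lambda\in\mathbb R$ such that*
$$J(p)=J(\rho)+J'(\rho)(p-\rho)+\lambda(p-\rho)^2+O(|p-\rho|^3).$$

**(b)** *Suppose $\lambda\ne0$. There are constants $v_n=(J'(\rho)+o(1))\sqrt n$ and $C_n=(J(\rho)+o(1))n$ with the following property. Assume that the initial law has relative entropy $o(\log n)$ with respect to $\nu^N$, and that $y\mapsto\varepsilon h_{ny}(0)$ converges in law in $C(\mathbb T)$ to $H_0$. Then, for every $T$,*
$$H^n_t(y)=\varepsilon h_{n(y+v_nt)}(t)-C_nt$$
*converges in law in $D([0,T];C(\mathbb T))$ to the Cole–Hopf solution, started from $H_0$, of*
$$\partial_tH=D\,\partial_y^2H+\lambda(\partial_yH)^2+\sqrt{2\chi D}\,\dot{\mathcal W}.$$

Differentiating in $y$ gives convergence of the density field to the stochastic Burgers equation. Bernoulli initial data are covered by conditioning on $N$. Every continuous $H_0$ with $H_0(0)=0$ is attainable, by conditioning $\nu^N$ on a slowly shrinking tube around it.

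### Previous results

Bertini and Giacomin [2] treated simple exclusion, using Gärtner's exact exponential transform. Gonçalves and Jara [6] treated $b=ar\eta_1(1-\eta_0)$ under the *gradient condition* $rj=\tau w-w$, which makes Bernoulli measures invariant. They pointed out that essentially nothing is known about the invariant measures otherwise. The uniqueness theorem of Gubinelli and Perkowski [9] turned their result into a convergence theorem. Extensions such as [3, 7, 15] also have explicit invariant measures.

To my knowledge, the best result without such structure is due to Yang [16]. There $r$ is constant and the non-gradient perturbation has size $n^{-1}$, too small to affect $\lambda$. Yang identifies an obstruction to his method at size $n^{-3/4}$, and states the critical case $n^{-1/2}$ as a prediction.

The theorem above covers the critical case and all smaller sizes, and it allows non-gradient $r$. For the model of [6] it gives $J(p)=-a\chi(p)D(p)$, which is their Einstein relation with the variational diffusivity.

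The theorem does not cover the infinite line or deterministic microscopic initial configurations. The latter are allowed in [16].

### Method

Section 3 shows that correctors for $S$ can be truncated at range $\ell$ with error $\ell^{-9/2+o(1)}$. Existing quantitative non-gradient theory [5, 8] gives an unspecified positive exponent, which would not suffice here. Our proof is a compactness and Liouville argument in the spirit of Avellaneda and Lin [1].

Sections 4 and 5 use these correctors to construct an exactly stationary process that is close to ours in total variation. Sections 6 and 7 combine the multiscale argument of [6] with an approximate exponential transform, an approach used in [3, 15, 16].

## 2. Preliminaries

Write $\nu=\nu_\rho$, with norms $\|\cdot\|_q$ and inner product $\langle\cdot,\cdot\rangle$. On $\mathbb Z$, put
$$\mathcal E(f)=-\langle f,Sf\rangle\asymp\sum_x\|\nabla_xf\|_2^2,\qquad \|f\|_{(s)}^2=\|f\|_2^2+s^2\mathcal E(f),\qquad R_s=(1-s^2S)^{-1}.$$
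The resolvent $R_s$ is a contraction on every $L^q$.

A function has *range* $m$ if it depends only on the sites in $[-m,m]$. Let $\Pi_m$ be conditional expectation given these sites. Let $E_A$ integrate out the sites in $A$. Call $w$ *odd at $x$* if $\sigma_xw=-w$.

Write $f\sim g$ if $f-g=(\tau-1)W$ with $W$ local. Then $\sum_x(\tau_xu)\nabla_xF\sim u\,\mathrm dF$. If $f\sim0$ has range $m$, then $f=(\tau-1)W$ for the centered function $W=-\sum_{k=0}^{2m}\Pi_m\tau_kf$. In particular $\|W\|_q\le Cm\|f\|_q$. If $F$ has range $m$, then
$$\|\mathrm dF\|_2\le C\sqrt{m\mathcal E(F)},\qquad \|\mathrm dF\|_q\le Cm\|F\|_q.\tag{1}$$

Put $\xi_x=(\eta_x-\rho)/\sqrt\chi$. The products $\xi_A$ form an orthonormal basis, and $|A|$ is called the degree. On functions of bounded degree, all $L^q$ norms with $2\le q<\infty$ are equivalent, by hypercontractivity. For $g$ of range $m$, put $\mu_d(g)=\sum_{|A|=d}\langle g,\xi_A\rangle$. Then
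$$\nu_p(g)=\sum_d\mu_d(g)\Big(\frac{p-\rho}{\sqrt\chi}\Big)^d,\qquad |\mu_d(g)|\le\binom{2m+1}{d}^{1/2}\|g\|_2.\tag{2}$$
All $\mu_d$ vanish on odd functions and on functions $g\sim0$. Let $e_{d,m}$ be the average of $\xi_A$ over the $d$-element subsets of $[-m,m]$. Then $\mu_{d'}(e_{d,m})=\delta_{dd'}$ and $\|e_{d,m}\|_q\le C_{d,q}m^{-d/2}$.

We use three published results.

**Spectral gap [13].** Let $\mathcal G_m$ be generated by $\sum_{|x|\le m}\eta_x$ and the sites outside $[-m,m]$. Conditionally on $\mathcal G_m$, the variance of $f$ is at most $Cm^2$ times the expectation of $\sum_{-m\le x<m}(\nabla_xf)^2$.

If $\nu(g|\mathcal G_m)=0$, solve $\sum_{-m\le x<m}\nabla_xf=g$ and put $w_x=\nabla_xf$. Then $w_x$ is odd at $x$, and
$$g=\sum_xw_x,\qquad \sum_x\|w_x\|_2\le Cm^{3/2}\|g\|_2,\qquad \sum_x\|w_x\|_q\le C_qm^3\|g\|_q.\tag{3}$$
The last bound follows by interpolating the semigroup between $L^2$ and $L^\infty$.

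**Equilibrium fluctuations [4, Theorem 1].** For the symmetric dynamics on a ring, started from $\nu$, the diffusively rescaled density field converges in law to the stationary Ornstein–Uhlenbeck process with drift $D\Delta$.

**Stochastic heat equation [2, 12, 14].** On $\mathbb T$, the martingale problem for $\partial_tZ=D\partial_y^2Z+cZ\dot{\mathcal W}$ has a unique continuous solution in law. It is strictly positive if $Z_0$ is.

For a finite sequence $u=(u_d)_{d\geq0}$ of symmetric, compactly supported, piecewise continuous functions on $\mathbb R^d$, define
$$I_su=\sum_ds^{-d/2}\sum_{x_1<\dots<x_d}u_d(x/s)\,\xi_{x_1}\cdots\xi_{x_d}.$$

**Lemma 1.** *Let $2\le q<\infty$.*

*(a) If $g$ has range $m$, then $\|(1-\Pi_{m+Ks})R_sg\|_q\le Ce^{-cK/q}\|g\|_q$.*

*(b) $\sum_x\|(1-E_x)\Pi_mf\|_2^2\le C\|f\|_{(m)}^2$.*

*(c) If $u$ is smooth, then $R_sI_s(u-D\Delta u)-I_su\to0$ in $L^q$ as $s\to\infty$.*

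*Proof.* (a) This is a resolvent version of the cutoff estimate in [10]. Put $f_0=\Pi_0f$ and $f_k=(\Pi_k-\Pi_{k-1})f$. The operator $(\tau_xr)\nabla_x$ commutes with $\Pi_k$ unless $||x|-k|\le C$. So for $k\neq k'$, the product $\langle f_k,Sf_{k'}\rangle$ vanishes unless $|k-k'|\le C$, and it is bounded by $C\|f_k\|_2\|f_{k'}\|_2$.

For an eventually constant sequence $\psi$, write $\psi f=\sum\psi(k)f_k$. Then
$$\mathcal E(\psi f)-\mathcal E(f,\psi^2f)=\tfrac12\sum_{k,k'}(\psi(k)-\psi(k'))^2\langle f_k,Sf_{k'}\rangle .\tag{4}$$
Take $f=R_sg$ and $\psi(k)=\exp(c\min\{(k-m)_+/s,K\})$. This gives
$$\|\psi f\|_{(s)}^2\le\langle g,\psi f\rangle+Cc^2\|\psi f\|_2^2 .$$
For small $c$ the case $q=2$ follows. Interpolation with $L^\infty$ gives the rest.

(b) Choose $k\in(m,2m]$ with $\|f_k\|_2^2\le\|f\|_2^2/m$. Put $a_x=\|(1-E_x)\Pi_kf\|_2$. Then $a_k\le\|f_k\|_2$, and $|a_{x+1}-a_x|\le\|\nabla_xf\|_2$ for $-k\le x<k$. Hence $a_x\le Cm^{-1/2}\|f\|_{(m)}$. Square and sum.

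(c) Put $g=I_s(u-D\Delta u)$. First work on the ring $(-2Ks,2Ks]$, with $K$ large and fixed. The fluctuation theorem and the moment bounds give
$$\langle I_su,e^{ts^2S}I_sv\rangle\to\sum_d\frac1{d!}\int u_d\,e^{tD\Delta}v_d .$$
Indeed, for tensor powers $I_s$ is asymptotically a Hermite polynomial of the density field, and the general case follows by density. Integrating against $e^{-t}$ and $te^{-t}$, and expanding the square, shows that the ring resolvent $f'$ of $g$ satisfies $\|f'-I_su\|_2\to0$.

The difference $f=R_sg-f'$ is orthogonal to $(1-s^2S)\phi$ whenever $\phi$ has range $Ks$. Apply (4) with $\psi$ decreasing linearly from $1$ at $Ks/2$ to $0$ at $Ks$. We get $\|\psi f\|_2\le C/K$. Part (a), which also holds on the ring, bounds $(1-\psi)f$. Letting $K\to\infty$ gives convergence in $L^2$. Higher moments are bounded, so it holds in $L^q$. ∎

## 3. Correctors

Fix a power of two $s_0\ge4$ bounding the ranges of $rj$ and $\nabla_0b_n$. A *scale* is a power of two $s\ge s_0$. Sums over $s$ run over scales. An *$s$-atom* is a function of range $s$ with $\mu_0=\dots=\mu_8=0$. Put
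$$\|f\|_{s,q,\gamma}=\|f\|_q+\sup_{K=1,2,4,\dots}K^\gamma\|(1-\Pi_{Ks})f\|_q .$$

**Lemma 2.** *There are linear maps $a\mapsto F$ and $a\mapsto a'$, from $s$-atoms to functions of range $2s\log^2s$, such that $a+SF\sim a'$. For every fixed integer $q\ge2$ and every $\gamma<9/2$, as $s\to\infty$,*
$$s^{-2}\|F\|_q+\|SF\|_q\le C_q(\log s)\|a\|_q,\qquad \|a'\|_{s,q,\gamma}\le o(1)\|a\|_q .$$

*Proof.* Fix $q_0$, $\gamma\in(4,9/2)$ and $\delta>0$. It suffices to construct maps that, for large $s$ and all integers $2\le q\le q_0$, satisfy the first bound with a constant in place of $C_q\log s$ and the second with $\delta$ in place of $o(1)$. We then let $q_0\to\infty$, $\gamma\to9/2$ and $\delta\to0$ slowly with $s$. For small $s$, take $F=0$ and $a'=a$. Below, "small" means as small as we wish, uniformly for large $s$.

*Step 1: reduction to finitely many smooth functions.* Split $[-s,s]$ into $k$ nearly equal blocks. Let $\Xi\in\mathbb R^k$ be the vector of normalized block sums of $\xi$. It converges to a standard Gaussian vector, with all moments.

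Suppose $\|f\|_{(s)}\le1$. The spectral gap in each block gives $\|\Pi_sf-\nu(f|\Xi)\|_2\le C/k$. By Lemma 1(b), the part of $\Pi_sf$ of degree above $d$ has squared norm at most $C/d$. So $\Pi_sf$ is close to a polynomial in $\Xi$ of bounded degree and with bounded coefficients.

Partition $\mathbb R^k$ sufficiently finely into finitely many rectangles. Let $Q$ be conditional expectation given the rectangle containing $\Xi$. Then $(\Pi_s-Q)R_s$ has small norm on $L^2$. By duality and interpolation with $L^\infty$, the operator $R_s(\Pi_s-Q)$ has small norm on $L^q$.

Polynomials are dense in Gaussian $L^{q_0}$. A polynomial in $\Xi$ is asymptotic to $I_su$ for a step function $u$. So the indicator of each rectangle can be approximated in $L^{q_0}$ by some $I_su^i$, with $u^i$ smooth and supported in $(-1,1)$ in each variable. We obtain
$$a=\sum_i l_i(a)I_su^i+a'',$$
where the $l_i$ are finitely many linear forms, bounded on $L^2$ uniformly in $s$. The function $a''$ has range $s$, $\|a''\|_q\le3\|a\|_q$, and $\|R_sa''\|_q/\|a\|_q$ is small. By Lemma 1(a), $\|R_sa''\|_{s,q,\gamma}/\|a\|_q$ is also small. This handles $a''$, because $a''+S(s^2R_sa'')=R_sa''$.

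*Step 2: a Liouville theorem.* In the symmetric part of $L^2(\mathbb R^d,(1+|x|)^{2\gamma}dx)$, consider the span of all $\Delta v$ and $\sum_i\partial_iw$, with $v,w\in C_c^\infty$ symmetric. An element of its annihilator is a tempered harmonic function, hence a polynomial. It is symmetric, is invariant under diagonal translations, and has degree less than $\gamma-d/2$.

Such a polynomial is constant. For $d=1$ this is clear. For $d=2$ it is an even affine function of $x_1-x_2$. For $d\ge3$ its degree is at most two, so it equals $c+c'\sum(x_i-x_k)^2$, and harmonicity forces $c'=0$. For $d\geq9$ it is zero.

By the Hahn–Banach theorem, each $u^i$ can therefore be written as
$$u^i=D\Delta v+\sum_k\partial_kw+\sum_{d\le8}c_d1_{[-1,1]^d}+u',$$
with $u'$ compactly supported and small in the weighted norm. By hypercontractivity, $\|I_su'\|_{s,q,\gamma}$ is small.

*Step 3: return to the lattice.* By Lemma 1(a),(c) and Taylor's formula,
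$$S\big[s^2R_sI_s(v-D\Delta v)\big]=I_s(D\Delta v)+o(1),\qquad s(1-\tau)I_sw=I_s\Big(\sum_k\partial_kw\Big)+o(1),$$
in the norm $\|\cdot\|_{s,q,\gamma}$. Altogether,
$$a+SF=(\tau-1)W+a'+\sum_{d\le8}c_d(a)e_{d,s},$$
where $\|a'\|_{s,q,\gamma}/\|a\|_q$ is small and $F=s^2R_sf$. The functions $f,W$ have range $Cs$, and $\|f\|_q\le C\|a\|_q$. This gives the bounds on $F$ and $SF$.

Replace $F$ by $\Pi_{s\log^2s}F$. On functions of range $m$, the operator $S$ has norm at most $Cm$. By Lemma 1(a), the resulting change in $a'$ is smaller than every power of $s$. All terms are now local.

Applying $\mu_d$ gives $c_d(a)=-\mu_d(a')$. Since $\gamma>4$, (2) gives $|\mu_d(a')|\le Cs^{d/2}\|a'\|_{s,q,\gamma}$ for $d\le8$. So the last sum can be absorbed into $a'$. ∎

**Proposition 3.** *Let $g_s$ be $s$-atoms. There are centered functions $F_s$ and functions $\varrho_s$, of range $Cs\log^2s$, such that for every scale $m$,*
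$$\sum_{s\le m}(g_s+SF_s)\sim\varrho_m .$$
*For any integer $q\ge2$ and any real $\gamma<9/2$, the bounds $\|g_s\|_q\le As^{-\gamma}$ imply*
$$s^{-2}\|F_s\|_q+\|SF_s\|_q+\|\varrho_s\|_q\le C_{q,\gamma}As^{-\gamma}\log s.$$

*Proof.* Put $\tilde\Pi_mf=\Pi_mf-\sum_{d\le8}\mu_d(\Pi_mf)e_{d,m}$. Fix $\gamma'\in(\max(4,\gamma),9/2)$. The function $a'$ of Lemma 2 has $\mu_d(a')=0$ for $d\le8$. So (2) gives
$$\|a'-\tilde\Pi_ma'\|_q\le C(s/m)^{\gamma'}\|a'\|_{s,q,\gamma'}\qquad(m\geq s).$$
Telescoping from $m=2s$ writes $a'$ as a finite sum $\sum_{m>s}\mathsf T_{m,s}a$ of $m$-atoms, with $\|\mathsf T_{m,s}\|_{q\to q}\le o(1)(s/m)^{\gamma'}$ as $s\to\infty$.

Define $a_m=g_m+\sum_{s<m}\mathsf T_{m,s}a_s$. Since $\sum_{s<m}(m/s)^\gamma\|\mathsf T_{m,s}\|_{q\to q}\to0$, induction gives $\|a_s\|_q\le CAs^{-\gamma}$. Let $F_s$ be the function that Lemma 2 assigns to $a_s$, minus its mean. Put $\varrho_m=\sum_{s\le m<s'}\mathsf T_{s',s}a_s$. The identity and the bounds follow. ∎

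**Proof of part (a) of the Theorem.** Apply Proposition 3 to the single atom $rj$, and call the correctors $\phi_s$. Put $\phi^{(m)}=\sum_{s\le m}\phi_s$ and $\omega^{(m)}=j+\mathrm d\phi^{(m)}$. By (1),
$$r\omega^{(m)}\sim\varrho_m,\quad\|\varrho_m\|_q\le m^{-9/2+o(1)},\quad \|\mathrm d\phi_s\|_2\le s^{-3+o(1)},\quad\|\mathrm d\phi_s\|_q\le s^{-3/2+o(1)}.\tag{5}$$
Since $r\omega^{(m)}$ is odd, $\nu_p(\varrho_m)=0$ for all $p$. So (3) applies to $\varrho_m$.

Let $|p-\rho|\le(\sqrt m\log m)^{-1}$. On the sites involved, $d\nu_p/d\nu$ is bounded in $L^2$. By (3) under $\nu_p$, we have $r\omega^{(m)}\sim w$, with $w$ odd at $0$ and $\|w\|_{L^2(\nu_p)}\le m^{-3+o(1)}$.

For $u$ odd at $0$, the quantity $\nu_p(u\,\mathrm dF)=-2\sum_y\operatorname{Cov}_p(u,\tau_yF)$ depends only on the $\sim$-class of $u$. So $\nu_p(r\omega^{(m)}\mathrm dF)=\nu_p(w\,\mathrm dF)$ for all local $F$. Orthogonal projection gives
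$$\|\omega^{(m)}-\omega_p\|_{L^2(\nu_p)}\le m^{-3+o(1)}.\tag{6}$$
By (2) and (5), there are numbers $J_d$, linear in $b$, with
$$|\mu_d(b\omega^{(m)})-J_d|\le m^{d/2-3+o(1)}\qquad(d\le2).\tag{7}$$
The terms with $d\ge3$ in the expansion (2) of $\nu_p(b\omega^{(m)})$ total $O(|p-\rho|^3)$. Taking $m=|p-\rho|^{-2+o(1)}$ proves (a), with $(J_0,J_1,J_2)=(J(\rho),\sqrt\chi J'(\rho),\chi\lambda)$. ∎

## 4. Solving the stationarity equation approximately

From now on $b$ stands for $b_n$. Put $\zeta=n^\kappa$ and choose scales
$$\ell\asymp(\zeta/\varepsilon)^{2/3},\qquad \ell_0\asymp\zeta^{24}.$$
The constant $\kappa>0$ is small. Exponents $C$ in factors $\zeta^C$ never depend on $\kappa$.

Write $x\prec y$ if, for all $\delta,K>0$ and large $n$, we have $|x|\le n^\delta y+n^{-K}$, uniformly in scales and sites. Call $x$ *negligible* if $x\prec0$. Write $\|f\|_*\prec y$ if $\|f\|_q\prec y$ for every fixed $q<\infty$. All functions constructed below satisfy $\|g\|_*\prec n^C$. For such $g$, Hölder's inequality gives
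$$\|f\|_*\prec y\ \Longrightarrow\ \|fg\|_2\prec y\|g\|_2 .$$

Write $g\in X(\gamma)$ if $g=\sum_{s\le\ell}g_s$, where $g_s$ has range $\prec s$ and $\|g_s\|_2\prec s^{-\gamma}$. Write $g\in X(\gamma,\gamma^*)$ if also $\|g_s\|_*\prec s^{-\gamma^*}$.

**Corollary 4.** *Let $g\in X(\gamma,\gamma^*)$ with $\gamma^*\le\gamma<9/2$. Suppose $\mu_d(g)\prec\ell^{d/2-\gamma}$ for $d<2\gamma$. Then $g+S\sum_{s\le\ell}F_s\sim\varrho$, where $F_s$ is centered of range $\prec s$, $\varrho$ has range $\prec\ell$, and*
$$\|F_s\|_{(s)}\prec s^{2-\gamma},\qquad\|F_s\|_*\prec s^{2-\gamma^*},\qquad\|\varrho\|_2\prec\ell^{-\gamma}.$$

*Proof.* Choose a power of two $k\prec1$ such that each $g_s$ has range $ks$. Put $\mu_{d,s}=\mu_d(\sum_{s'\le s}g_{s'})$. Then $\mu_{d,s}\prec s^{d/2-\gamma}$: sum (2) over the lower scales if $d\ge2\gamma$, and over the higher scales otherwise. Apply Proposition 3 to the $ks$-atoms
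$$g_s-\sum_{d\le8}(\mu_{d,s}e_{d,ks}-\mu_{d,s/2}e_{d,ks/2}),$$
and add $\sum_{d\le 8}\mu_{d,\ell}e_{d,k\ell}$ to the remainder. ∎

Put $c=r+\varepsilon b$. For local $F$ and $\Psi=\sum_x\tau_xF$ on the ring,
$$\nu(e^\Psi Lf)=\nu\Big(e^\Psi f\sum_x\tau_x\Gamma(F)\Big),\qquad\Gamma(F)=(\sigma_0c)e^{\mathrm dF}-c.\tag{8}$$
We seek $F=\varepsilon F_1+\varepsilon^2F_2+\varepsilon^3F_3$. With $u_i=\mathrm dF_i$ and $b'=\sigma_0b$, the first Taylor coefficients of $\Gamma(F)$ are
$$\begin{aligned}\Gamma_1&=ru_1+\nabla_0b,\\ \Gamma_2&=ru_2+\tfrac12ru_1^2+b'u_1,\\ \Gamma_3&=ru_3+(ru_1+b')u_2+\tfrac16ru_1^3+\tfrac12b'u_1^2 .\end{aligned}$$

Since $\Gamma(F)e^\Psi$ is odd at $0$, its $\nu_p$-mean is zero. Expanding in $\varepsilon$, with the $F_i$ fixed, gives
$$\begin{aligned}\nu_p(\Gamma_2)&=-\langle\Gamma_1;F_1\rangle_p,\\ \nu_p(\Gamma_3)&=-\langle\Gamma_2;F_1\rangle_p-\langle\Gamma_1;F_2\rangle_p-\tfrac12\langle\Gamma_1;F_1;F_1\rangle_p.\end{aligned}\tag{9}$$
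The brackets denote joint cumulants, summed over all translates of each $F_i$. They depend only on the $\sim$-class of the first entry.

### First order

Proposition 3, applied to $\nabla_0b$, gives $F_1=\sum_{s\le\ell}F_{1,s}$ with
$$\|F_{1,s}\|_*\prec s^{-5/2},\quad\|SF_{1,s}\|_*\prec s^{-9/2},\quad\Gamma_1\sim\varrho^1,\quad\|\varrho^1\|_*\prec\ell^{-9/2}.$$
By (1), $u_1\in X(3,3/2)$.

### Second order

The trivial estimate puts the second-order source in $X(3)$, which just fails to suffice. The next lemma gains a power.

**Lemma 5.** *For $s\le\ell$, put $G=\sum_{s'\le s^{1/9}}F_{1,s'}$ and $g_s=\sum_x\tau_x(r\,\mathrm dG+b')\,\nabla_xF_{1,s}$. Then*
$$\sup_{\|f\|_{(s)}\le1}\langle f,g_s\rangle\prec s^{-19/6}.$$

*Proof.* We may assume $s^{1/9}\ge s_0$. In this proof put $F=s^{5/2}F_{1,s}$. We need the bound $s^{-2/3}$ with $F$ in place of $F_{1,s}$.

Replace $f$ by $\Pi_{k}f$, where $k\prec s$ exceeds all ranges below. By Lemma 1(b), both $\phi=f$ and $\phi=F$ satisfy
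$$\sum_x\|\nabla_x\phi\|_2^2\prec s^{-2},\qquad\sum_x\|(1-E_x)\phi\|_2^2\prec1,\tag{10}$$
where the sums run over the bonds and sites of $[-k,k]$. With $\theta=r\,\mathrm dG+\nabla_0b$, we have
$$2(r\,\mathrm dG+b')=(b+b')+r\,\mathrm dG+\theta .$$

*The first two terms.* If $\sigma_xa_x=a_x$ and $\|a_x\|_*\prec y$, then
$$\sum_x\langle f,a_x\nabla_xF\rangle=-\tfrac12\sum_x\langle\nabla_xf,a_x\nabla_xF\rangle\prec ys^{-2}.$$
This handles $b+b'$. Next, there is a sum $\bar G$ of $\prec s$ translates of $G$ with $\nabla_x\bar G=\tau_x\mathrm dG$ whenever $\nabla_xF\ne0$. It satisfies $\|\bar G\|_*\prec s$. We have
$$\sum_x(\tau_xr)\nabla_x\bar G\,\nabla_xF=\sum_x(\tau_xr)(\sigma_x\bar G+\bar G)\nabla_xF-2\bar G\,SF .$$
So the second term contributes $\prec s^{-1}$.

*The term $\theta$.* Apply the first-order equation at scale $s^{1/9}$, and then (3). This gives $\theta=\vartheta+(\tau-1)W$, where $\vartheta$ is odd at $0$ and $W$ is centered. All three functions have range $m\prec s^{1/9}$, and
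$$\|\vartheta\|_2\prec s^{-1/3},\qquad\|W\|_2\prec m.$$
Put $\Lambda_x=[x-m,x+m]$ and $f^x=E_{\Lambda_x\cup\Lambda_{x+1}}f$. Consider $\sum_x\langle f,(\tau_x\theta)\nabla_xF\rangle$. Replacing $f$ by $f^x$ costs $\prec m/s$, by (10). Since $f^x$ is independent of $\tau_x\vartheta$, removing $\vartheta$ then costs $\prec s^{-1/3}s^{-1/2}$.

Put $P_x=E_{\Lambda_x}((\tau_xW)F)$. The function $(\tau-1)W$ is odd at $0$, so what remains is
$$-2\sum_x\langle f^x,P_{x+1}-P_x\rangle=2\sum_x\langle f-f^x,P_{x+1}-P_x\rangle,$$
by telescoping.

Let $\mathsf C$ be the cyclic permutation of $\Lambda_x\cup\Lambda_{x+1}$ that shifts $\Lambda_x$ onto $\Lambda_{x+1}$. It fixes $f^x$, and $P_{x+1}=\mathsf CE_{\Lambda_x}((\tau_xW)\mathsf C^{-1}F)$. Also $\|P_x\|_2\le\|W\|_2\|F-E_{\Lambda_x}F\|_2$. Hence the $x$-th inner product is at most
$$\|W\|_2\big(\|\mathsf Cf-f\|_2\|F-E_{\Lambda_x}F\|_2+\|f-f^x\|_2\|\mathsf CF-F\|_2\big)$$
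in absolute value. Since $\mathsf C$ is a product of $2m+1$ adjacent exchanges, (10) bounds the sum by $\prec m^3/s\prec s^{-2/3}$. ∎

Expanding $u_1^2$ by scales gives $\frac12ru_1^2+b'u_1\sim\sum_s(g_s+g_s')$. Here $g_s'$ is $\mathrm dF_{1,s}$ times a function with $\|\cdot\|_*\prec(s^{1/9})^{-3/2}$. So $\sum g_s'\in X(19/6,3/2)$.

For $g_s$, use $g_s+S(s^2R_sg_s)=R_sg_s$. Lemma 5 gives $\|R_sg_s\|_{(s)}\prec s^{-19/6}$, and trivially $\|R_sg_s\|_*\prec s^{-3/2}$. By Lemma 1(a), we can truncate $R_sg_s$ at range $\prec s$ while changing it and $SR_sg_s$ negligibly. So the correctors $s^2R_sg_s$ reduce the source to an element of $X(19/6,3/2)$.

It remains to check the condition on $\mu_d$. By (2), for $f$ of range $m$ we have $|\nu_p(f)|\le C\|f\|_2$ on the complex disc $|p-\rho|\le m^{-1/2}$. Thus (9) gives $\nu_p(\Gamma_2)\prec\ell\cdot\ell^{-9/2}$ on a disc of radius $n^{-o(1)}\ell^{-1/2}$. Since $ru_2$ is odd, Cauchy's estimate shows that the source has $\mu_d\prec\ell^{d/2-7/2}$.

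Corollary 4 now yields a centered $F_2$, which includes the correctors $s^2R_sg_s$, with
$$F_2\in X(7/6,-1/2),\qquad u_2\in X(5/3,-3/2),\qquad\Gamma_2\sim\varrho^2,\qquad\|\varrho^2\|_2\prec\ell^{-19/6}.$$

### Third order

The source $\Gamma_3-ru_3$ lies in $X(5/3,-3/2)$. The only nontrivial case is a piece of $u_1$ at scale $s$ times a piece of $u_2$ at scale $s'\le s$. Its $L^2$ norm is
$$\prec\min\{s^{-3/2}s'^{-5/3},\,s^{-3}s'^{3/2}\}\le s^{-9/4}.$$
As before, (9) gives $\mu_d\prec\ell^{d/2}(\ell^{-13/6}+\ell^{-3}+\ell^{-5/2})$. Corollary 4 gives $F_{3,s}$ with $\|\mathrm dF_{3,s}\|_2\prec s^{-1/6}$. Take $F_3=\sum_{s\le\ell_0}F_{3,s}$. Then $\|F_3\|_*\prec\zeta^C$, and
$$\Gamma_3\sim w^3+\varrho^3,\qquad\|w^3\|_2\prec\zeta^{-4},\qquad\|\varrho^3\|_2\prec\ell^{-5/3},$$
where $w^3=-r\sum_{\ell_0<s\le\ell}\mathrm dF_{3,s}$ is odd at $0$.

### The remainder

The coefficient $\Gamma_4$ is a combination of $u_1^4$, $u_1^3$, $u_1^2u_2$, $u_1u_2$, $u_2^2$, $u_1u_3$ and $u_3$. In each product of pieces, bound the piece of largest scale in $L^2$ and the others in $\|\cdot\|_*$. This gives $\Gamma_4\in\zeta^CX(1/6,-3)$. By Corollary 4,
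$$\Gamma_4\sim\nu(\Gamma_4)+w^4+\varrho^4,\qquad\|w^4\|_2\prec\zeta^C\ell^{4/3},\qquad\|\varrho^4\|_2\prec\zeta^C\ell^{-1/6},$$
with $w^4$ odd at $0$.

We have $\|F\|_*\prec\varepsilon$. Let $\bar F$ be $F1_{|F|\le\varepsilon\zeta}$ minus its mean, and put $U=\mathrm d\bar F$. Then $\bar F-F$ is negligible in every $L^q$, $\|U\|_\infty=o(1)$, and $\|U\|_*\prec\varepsilon\zeta$.

Since $\|u_2^2\|_2\prec1$ and $\|\varepsilon u_2\|_*\prec\zeta$, Taylor's formula gives
$$\Big\|\Gamma(\bar F)-\sum_{i\le4}\varepsilon^i\Gamma_i\Big\|_2\prec\varepsilon^5\zeta^C.$$
Put $w=\varepsilon^3w^3+\varepsilon^4w^4$ and write $w=\frac12w(1+e^U)-\frac12w(e^U-1)$. Collecting the estimates and using $\varepsilon\ell^{3/2}\asymp\zeta$, we obtain
$$\Gamma(\bar F)\sim\tfrac12w(1+e^U)+g+\text{const},\qquad\|w\|_2+\ell^{3/2}\|g\|_2\prec\varepsilon^3\zeta^{-2}.\tag{11}$$
Here $w$ is odd at $0$, and all ranges are $\prec\ell$.

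## 5. A stationary approximation

From now on $\Psi=\sum_x\tau_x\bar F$. Proposition 3 gives $\sum_s\sqrt s\,(\log s)\|F_{1,s}\|_2\le C$. The contributions of $F_2$ and $F_3$ carry extra powers of $\varepsilon$. So for every interval $I$,
$$\Big\|\sum_{x\in I}\tau_x\bar F\Big\|_2\le C\varepsilon\sqrt{|I|}.\tag{12}$$
If $|I|\prec\ell$, this sum is bounded by $n^{-1/7}$. Split the ring into an even number of such arcs, long enough that alternate sums are independent. This gives $\nu(e^{a\Psi})\le e^{Ca^2}$ for $|a|\le n^{1/7}$.

Put $M=(\log n)^{2/3}$. The event $|\Psi|>M$ has negligible probability. Let $\bar\Psi$ be $\Psi$ clipped to $[-M,M]$, and define
$$\pi\propto e^{\bar\Psi}\nu^N,\qquad\mathcal D(f)=\sum_x\pi((\nabla_xf)^2).$$
The density $d\pi/d\nu^N$ and its inverse are at most $e^{2M}\prec1$. We also have $\nu(\sum\eta_x=N)\ge c\varepsilon$, and $\nu^N(|g|)\le C\nu(|g|)$ if $g$ depends on at most $n/2$ sites. So negligible bounds and norm bounds for local functions transfer from $\nu$ to $\pi$.

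Say that $V$ is *balanced of size $m$* if $\pi(V|\mathcal G_m)=0$. Also call $V$ balanced of size $1$ if $Ve^{\bar\Psi}$ is odd at some site. In either case, for $|\varphi_x|\le1$,
$$\Big|\pi\Big(f\sum_x\varphi_x\tau_xV\Big)\Big|\le n^{1/2+o(1)}m^{3/2}\|V\|_{L^2(\pi)}\mathcal D(f)^{1/2}.\tag{13}$$
In the first case, subtract $\nu(f|\mathcal G_m)$ from $f$, apply the spectral gap, and note that each bond lies in $2m$ translates of the box. In the second case, use $\pi(Vf)=-\frac12\pi(V\nabla_yf)$.

The next lemma is an equivalence of ensembles. For $\alpha=O(\varepsilon)$, put $Y_m=\exp\big(\alpha\sum_{x=-m}^0(N/n-\eta_x)\big)$. Let $\nu^z$ be the normalized product measure obtained by weighting each site of $\nu$ by $e^{z\eta_x}$.

**Lemma 6.** *Let $\ell\le\ell_*\prec\ell$ bound the ranges of $\bar F$ and $g$. There is a function $\Phi_g(z)$, linear in $g$ and analytic for $|z|\le c\ell_*^{-1/2}$, with $\Phi_1=1$ and the following properties.*

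*(a) $|\Phi_g(z)|\le C\|g\|_2$ and $\Phi_g(z)-\nu^z(g)\prec\varepsilon\sqrt\ell\,\|g\|_\infty$.*

*(b) If $\alpha=0$, then $\Phi_g=0$ whenever $g\sim0$ or $ge^\Psi$ is odd at $0$.*

*(c) For $\ell_*\log^4n\le m\le n/10$,*
$$\|\pi(Y_mg|\mathcal G_m)\|_{L^2(\pi)}\prec\sup_{|z|\le2m^{-1/2}\log n}|\Phi_g(z)|.$$

*Proof.* Work on $\mathbb Z$ and fix the configuration outside $\Lambda=[-m,m]$. Split $\Lambda$ into blocks $B_i$ of length $2\ell_*+1$, with $B_0$ centered at $0$ and the remainders added to the end blocks. The weight $Y_me^{\Psi+z\sum_\Lambda\eta_x}$ is proportional to
$$\prod_ia_i(B_i)\prod_i k_i(B_i,B_{i+1}),\qquad a_i=e^{z\sum_{B_i}(\eta_x-\rho)}.$$
Here $\|a_i-1\|_2\le1/10$ and $\|k_i-1\|_\infty\le Cn^{-1/7}$. For the interior factors, (12) also gives $\|k_i-1\|_2\le C\varepsilon\sqrt{\ell_*}$.

Integrating out the blocks from the left iterates the maps
$$\psi\mapsto1+\frac{E_{B_i}[\psi a_i(k_i-1)]}{\nu(\psi a_i)} .$$
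These map the set $\|\psi-1\|_\infty\le1/4$ into itself, with Lipschitz constant $O(n^{-1/7})$. The same holds from the right. So the normalized expectation of $g$ has the form $\nu(ga_0\psi_-\psi_+)/\nu(a_0\psi_-\psi_+)$. It converges as $m\to\infty$, with error $Ce^{-cm/\ell_*}\|g\|_2$, uniformly in the exterior configuration. Call the limit $\Phi_g(z)$.

Since $\|\psi_\pm-1\|_2\le C\varepsilon\sqrt{\ell_*}$, part (a) follows. For $\alpha=0$ and real $z$, the limit is the unique Gibbs measure of a translation-invariant, finite-range interaction on $\mathbb Z$. This gives (b) for real $z$, and then for all $z$ by analyticity.

For (c), let $N_\Lambda=\sum_\Lambda\eta_x$. We may restrict to values $N_\Lambda=k$ with $|k-\rho|\Lambda||\le M\sqrt m$, and replace $\bar\Psi$ by $\Psi$ in the numerator. The denominator $\nu(e^{\bar\Psi}|\mathcal G_m)$ is at least $e^{-M}$.

Choose $y=O(M/\sqrt m)$ so that $\nu^y$ has density $k/|\Lambda|$. Let $P\propto Y_me^\Psi\nu^y_\Lambda$, with the exterior fixed. Then
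$$\nu(gY_me^\Psi|\mathcal G_m)=\frac{\nu^y_\Lambda(Y_me^\Psi)}{\nu^y(N_\Lambda=k)}\int_{-\pi}^{\pi}P\big(ge^{i\theta(N_\Lambda-k)}\big)\frac{d\theta}{2\pi}.$$
The denominator here is at least $cm^{-1/2}$. The $q$-th moment of the numerator over the exterior is at most
$$\|d\nu^y_\Lambda/d\nu_\Lambda\|_{1+1/M}\,\|(Y_me^\Psi)^q\|_{1+M}\le e^{C_qM}\prec1.$$
So for each $\delta>0$ the numerator is at most $n^\delta$, for all these $k$, outside a negligible event.

For $|\theta|\le m^{-1/2}\log n$, the integrand is at most $|\Phi_g(y+i\theta)|$ plus a negligible error. For larger $|\theta|$, condition on the even blocks. The odd blocks become independent, and each has law at least $\frac12\nu^y$. So the integrand is at most $C\|g\|_2\exp(-c\min\{m/\ell_*,m\theta^2\})$, which is negligible. ∎

**Proposition 7.** *There is a generator $\hat L$ with invariant measure $\pi$ whose jump rates dominate those of $L$. Started from $\pi$, the processes generated by $n^2L$ and $n^2\hat L$ are at total variation distance $\prec\zeta^{-2}$ on $[0,T]$.*

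*Proof.* Apply Lemma 6 with $\alpha=0$ to (11). Part (b) gives $\Phi_{g+\mathrm{const}}=0$. By (a), the constant is $O(\|g\|_2)$, so we absorb it into $g$. By (c), $g$ is balanced of size $\prec\ell$, up to a negligible error. The term $w(1+e^U)$ is balanced of size $1$, up to a negligible error.

By (8), (13) and the Riesz representation theorem,
$$\pi(Lf)=\sum_x\pi(q_x\nabla_xf)+\pi(Vf),\qquad\sum_x\pi(q_x^2)\prec n\varepsilon^6\zeta^{-4}=n^{-2}\zeta^{-4},$$
where $\pi(|V|)$ is negligible and $\pi(V)=0$.

Increase the exchange rate at bond $x$ by $q_x^-+(\sigma_xq_x^+)e^{\nabla_x\bar\Psi}$. A change of variables shows that this cancels the first sum. Next add extra jumps $\eta\to\eta'$ at rate $V^+(\eta)V^-(\eta')\pi(\eta')/\pi(V^+)$. These cancel $\pi(Vf)$. The resulting generator $\hat L$ preserves $\pi$.

In the stationary process, an extra jump occurs before time $T$ with negligible probability. The relative entropy of this process with respect to the one with the extra jumps but the original exchange rates is at most $Cn^2T\sum_x\pi(q_x^2)\prec\zeta^{-4}$. Pinsker's inequality finishes the proof. ∎

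Let $\hat{\mathbb P}$ be the law of the stationary process, with $h_0(0)=0$ and with $h_0$ unchanged by extra jumps. It visits any $\pi$-negligible set before time $T$ with negligible probability. Indeed, the mean entrance rate equals the mean exit rate, which is negligible by Cauchy–Schwarz.

## 6. A weighted Boltzmann–Gibbs principle

Let $\lambda_n\to\lambda$ be the coefficient in part (a) of the Theorem for $b_n$. Put
$$\beta=\lambda_n/D,\qquad\alpha=\beta\varepsilon,\qquad Z_x(t)=\exp(\alpha h_x(t)-\beta C_nt).$$
The constant $C_n$ is chosen later. No estimate or coefficient in this section depends on it. Let $\mathfrak t$ be the minimum of $T$ and the first time that $\max_xZ_x>\log n$. Define the seminorm
$$[g]=\sup_\varphi\hat{\mathbb E}\sup_{t\le\mathfrak t}\Big|\int_0^t\sqrt n\sum_x\varphi_x(t')Z_x(t')\,\tau_xg(\eta(t'))\,dt'\Big|,$$
where the supremum is over deterministic $\varphi$ with $|\varphi|\le1$. Let $\bar m$ be the largest scale below $n/10$, and put $Y=Y_{\bar m}$. Then $Z_x=Z_{x-\bar m-1}\tau_xY$.

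**Lemma 8.** *Suppose $Yg=\sum_iV_i+V'$, where $V_i$ is balanced of size $m_i$, with its box or bond inside $[-\bar m,\bar m]$. Then*
$$[g]\prec B+n^{3/2}\|V'\|_{L^1(\pi)},\qquad B=\sum_im_i^{3/2}\|V_i\|_{L^2(\pi)}.$$

*Proof.* This is the Kipnis–Varadhan argument [11] for the pair $(\eta,h_0)$. The measure $\hat\pi=\pi\otimes(\varepsilon\cdot\text{counting})$ is invariant for this pair.

Put $\Theta_x=Z_{x-\bar m-1}1\{Z_{x-\bar m-1}\le\log n\}$. It is unchanged by exchanges inside $x+[-\bar m,\bar m]$. Its $L^1$ and $L^2$ norms in the height variable are $O(\log n)$. Therefore the proof of (13) applies to $\mathsf V_t=\sqrt n\sum_{x,i}\varphi_x\Theta_x\tau_xV_i$. It gives $|\hat\pi(\mathsf V_tf)|\le n^{1+o(1)}B\,\hat{\mathcal D}(f)^{1/2}$, where $\hat{\mathcal D}$ is defined using $\hat\pi$.

For $t_1<t_2$, put $f_t=\int_t^{t_2}e^{(t'-t)n^2\hat L}\mathsf V_{t'}\,dt'$. The Markov property and the energy identity for $f_t$ give
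$$\tfrac12\mathbb E_{\hat\pi}\Big(\int_{t_1}^{t_2}\mathsf V_t\,dt\Big)^2=\int_{t_1}^{t_2}\hat\pi(\mathsf V_tf_t)\,dt\ge cn^2\int_{t_1}^{t_2}\hat{\mathcal D}(f_t)\,dt .$$
So the left side is $\prec B^2(t_2-t_1)$. Dyadic chaining over $\log^2n$ levels inserts the supremum in time. The integral of $|\mathsf V_t|$ over the finest intervals is negligible. The term $V'$ is bounded directly in $L^1$.

Finally, restrict $\hat\pi$ to initial heights with $-1\le\alpha h_0\le0$. This set has mass bounded below. Such a vertical shift multiplies $Z$ by a constant in $[e^{-1},1]$, and leaves the cutoffs inactive before $\mathfrak t$. This transfers the bound to $\hat{\mathbb P}$. ∎

Put $U_y=\tau_yU+\alpha j1_{y=0}$. If $w$ is odd at $y$ and has range $\prec\ell$, then $Yw(1+e^{U_y})e^\Psi$ is odd at $y$. Hence
$$[w(1+e^{U_y})]\prec\|w\|_2 .\tag{14}$$

**Lemma 9.** *Let $0<\delta\le1$. Suppose $g\in\varepsilon\delta\sqrt\ell\,X(3/2)$ and $\mu_2(g)\prec\varepsilon\delta$. There are constants $a_0,a_1$ with*
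$$a_i-\mu_i(g)\prec\zeta^2\varepsilon\delta\ell^{-1/2},\qquad[g-a_0-a_1\xi_1]\prec\zeta^2\delta .$$

*Proof.* Subtracting $\mu_0(g)+\mu_1(g)\xi_1$, we may assume that $\mu_0(g)=\mu_1(g)=0$.

*Small scales.* For $f$ of range $m$, we have $\nu(f|\mathcal G_m)=\sum_d\mu_d(f)e_{d,m}$. Apply this and (2) to the pieces of $g$ of range at most $m$, and bound the other pieces in $L^2$. For $m\prec\ell$ we get
$$\|\nu(g|\mathcal G_m)\|_2\prec|\mu_2(g)|/m+\varepsilon\delta\sqrt\ell\,m^{-3/2}\prec\varepsilon\delta\sqrt\ell\,m^{-3/2}.$$
Telescope over scales up to the range of $g$, and use (3). This gives $g=\sum_yw_y+g'$, with $w_y$ odd at $y$ and
$$\sum_y\|w_y\|_2\prec\varepsilon\delta\sqrt\ell,\qquad\|g'\|_2\prec\varepsilon\delta/\ell .$$
By (14), we may replace $g$ by $g''=g'-\frac12\sum_yw_y(e^{U_y}-1)$. With $\delta'=\zeta^2\delta$, we have $\|g''\|_2\prec\varepsilon\delta'/\ell$.

*Large scales.* Lemma 6(a) and Cauchy's estimate give, on the disc of half the radius,
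$$\Phi_{g''}'\prec\varepsilon\delta'\ell^{-1/2},\qquad\Phi_{g''}''\prec\varepsilon\delta',\qquad\Phi_{\xi_1}'=\sqrt\chi+o(1),\qquad\Phi_{\xi_1}''\prec\zeta .$$
So there are $a_0,a_1\prec\varepsilon\delta'\ell^{-1/2}$ for which $f=g''-a_0-a_1\xi_1$ satisfies $\Phi_f(z)\prec\varepsilon\delta'|z|^2$.

The ratio $Y/Y_m$ is $\mathcal G_m$-measurable and has bounded moments. Lemma 6(c) therefore gives $\|\pi(Yf|\mathcal G_m)\|_{L^2(\pi)}\prec\varepsilon\delta'/m$.

Telescope from $m\asymp\ell_*\log^4n$ to $\bar m$, and apply Lemma 8. The first difference costs $\ell^{3/2}\|f\|_2\prec\varepsilon\ell\delta'$. Each later difference costs $\varepsilon\delta'\sqrt m$. The final term costs $n^{3/2}\varepsilon\delta'/\bar m$. Each of these is $\prec\delta'$. ∎

## 7. Proof of part (b)

### The corrected exponential transform

Take $\phi=\phi^{(\ell_0)}$ and $\omega=\omega^{(\ell_0)}$ from Section 3. Then
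$$rj+S\phi=(\tau-1)W+\varrho,\qquad\nu(W)=0,\quad\|W\|_*\prec\ell_0,\quad\|\varrho\|_*\prec\ell_0^{-9/2}.\tag{15}$$
Let $m\prec\ell_0$ exceed all the ranges here. Put $\tilde Z_x=Z_x(1+\alpha\tau_x\phi)$. Only the exchange at bond $0$ changes $Z_0$, so
$$L\tilde Z_0=Z_0\big[(r+\varepsilon b)(e^{\alpha j}-1)(1+\alpha\sigma_0\phi)+\alpha L\phi\big].$$
Write $\partial f_x=n(f_{x+1}-f_x)$. Using (15) and $Z_1=Z_0e^{\alpha(N/n-\eta_1)}$, we get
$$n^2L\tilde Z_x=\beta\sqrt n\,\partial(Z_x\tau_xW)+\beta n^{3/2}Z_x\tau_xg,\qquad g=\varrho+\varepsilon g_1+\varepsilon^2g_2.\tag{16}$$
Here $g_1,g_2$ have range $\prec\ell_0$ and $\|\cdot\|_*\prec\zeta^C$, and
$$g_1=bj+L_1\phi+\beta\big[r(\tfrac12j^2+j\sigma_0\phi)+(\eta_1-\rho)\tau W\big].$$

We show that our choice of $\beta$ cancels the quadratic part of $g_1$. First pair (15) under $\nu$ with $\sum_{|x|\le m}x(\eta_x-\rho)$, whose $\nabla_x$ is $\tau_xj$. The left side gives $-\frac12\nu(rj\omega)$. Since $\nu(rj\omega_\rho)=2\chi D$, (6) yields
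$$\sqrt\chi\,\mu_1(W)+\chi D\prec\ell_0^{-3}.\tag{17}$$
Next pair (15) under $\nu_p$ with $A=\sum_{x=1}^m(\eta_x-\rho)$. This gives
$$-\nu_p\big(r(\tfrac12j^2+j\sigma_0\phi)\big)=\operatorname{Cov}_p(W,\eta_0)+\nu_p(\varrho A).$$
Therefore
$$\nu_p(g_1)=\nu_p(b\omega)+\beta(p-\rho)\nu_p(W)-\beta\nu_p(\varrho A).$$
By (2), (7), (17) and $\beta D=\lambda_n$,
$$\mu_0(g_1)\to J(\rho),\qquad\mu_1(g_1)\to\sqrt\chi J'(\rho),\qquad\mu_2(g_1)\prec\ell_0^{-2}.$$

By (3), $\varrho=\sum_yw_y$, with $w_y$ odd at $y$ and $\sum_y\|w_y\|_q\prec\ell_0^{-3/2}$ for every $q$. By (14), we may replace $\varrho$ by
$$-\tfrac12\sum_yw_y(e^{U_y}-1)=-\tfrac\varepsilon2\sum_yw_y(\tau_yu_1+\beta j1_{y=0})+\varrho',\qquad\|\varrho'\|_2\prec\varepsilon^2\zeta^C.$$
Since $u_1\in X(3)$, this function lies in $\varepsilon\zeta^CX(3/2)$ and has $\mu_d\prec\varepsilon\ell_0^{-1/2}$ for $d\le2$. After this replacement, Lemma 9 applies to $g$ with $\delta=\zeta^{-12}$. It also applies to $\varepsilon^2W$ and $\varepsilon^2\phi$, with $\delta=\varepsilon\zeta^C$.

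Write $\approx$ for equality up to a bounded linear combination of fields $n^{3/2}Z_x\tau_xf$ with $[f]\prec\zeta^{-10}$, and of their $\partial$-derivatives. Because $Z_{x+1}/Z_x$ is affine in $\eta_{x+1}$,
$$\sqrt\chi\,\xi_{x+1}Z_x=-(1+O(\varepsilon))\frac\varepsilon\beta\,\partial Z_x+O(\varepsilon)Z_x,$$
with deterministic coefficients. Lemma 9 thus gives, again with deterministic coefficients,
$$\begin{aligned}\beta n^{3/2}Z_x\tau_xg&\approx\beta n(J(\rho)+o(1))Z_x-\sqrt n(J'(\rho)+o(1))\partial Z_x,\\ \beta\sqrt n\,Z_x\tau_xW&\approx o(\sqrt n)Z_x+(D+O(\zeta^{-20}))\partial Z_x,\\ n(\tilde Z_x-Z_x)&\approx O(\sqrt n\,\zeta^C)Z_x+O(\zeta^C)\partial Z_x .\end{aligned}$$
Substitute these relations and (16) into $n^2L\tilde Z-\beta C_n\tilde Z+v_n\partial\tilde Z$. Choose $C_n$ to cancel the coefficient of $Z$, and then $v_n$ to cancel that of $\partial Z$. These constants have the stated asymptotics, and
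$$n^2L\tilde Z-\beta C_n\tilde Z+v_n\partial\tilde Z\approx(D+O(\zeta^{-20}))\,\partial^2Z .\tag{18}$$

### The martingale problem

Put $Z^n_t=e^{\beta H^n_t}$ and $\mathcal Z_t(\varphi)=n^{-1}\sum_x\varphi(x/n-v_nt)\tilde Z_x(t)$. Call a configuration *good* if:

- $|\tau_x\phi|$ and $|\sigma_y\tau_x\phi|$ are at most $\zeta$ for all $x,y$;
- $|h_x-h_y|\le|x-y|^{1/2}\log n$ for all $x,y$;
- every average of $\tau_x(r\omega^2)$ over $\lfloor n^{1/4}\rfloor$ consecutive sites is within $\zeta^{-1}$ of $2\chi D$.

By (5), (6) and moment bounds for sums of finitely dependent variables, the other configurations form a negligible set.

For the original process, Dynkin's formula reads
$$\mathcal Z_t(\varphi)=\mathcal Z_0(\varphi)+D\int_0^t\mathcal Z_{t'}(\varphi'')\,dt'+\mathsf M_t(\varphi)+\mathcal R_t(\varphi),\tag{19}$$
where $\mathsf M$ is a martingale and $\mathcal R$ is an explicit time integral along the path.

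Take $\varphi_k(y)=e^{2\pi iky}$ with $|k|\le\zeta$. Stop at $\mathfrak t$ or on leaving the good set, whichever comes first. By (18) and summation by parts, $\hat{\mathbb E}\sup_t|\mathcal R_t(\varphi_k)|\prec\zeta^{-9}$. The discretization errors are $O(\varepsilon\zeta^C)$.

Let $\mathcal B$ be the event that the process leaves the good set before $T$, or that
$$\sum_{|k|\le\zeta}\sup_{t\le\mathfrak t}|\mathcal R_t(\varphi_k)|>\zeta^{-5}.$$
Then $\hat{\mathbb P}(\mathcal B)\prec\zeta^{-3}$. By Proposition 7 and $d\nu^N/d\pi\prec1$, the original process started from $\nu^N$ gives $\mathcal B$ probability at most $n^{-\kappa}$. Under our initial law, the entropy inequality gives
$$\mathbb P(\mathcal B)\le\frac{o(\log n)+\log2}{\kappa\log n}\to0 .$$

From now on we work under $\mathbb P$. Let $\mathfrak t'\le\mathfrak t$ be the time obtained by also stopping when either condition defining $\mathcal B$ first occurs. By tightness of $Z_0^n$, we may work on the event that $\|Z_0^n\|_\infty$ is at most a large constant.

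Let $\varphi$ be a real trigonometric polynomial of degree at most $\zeta$. From a good configuration, an exchange at $x$ changes $\mathcal Z(\varphi)$ by
$$\frac\alpha nZ_x\big[\varphi(x/n-v_nt)\,\tau_x\omega+O(\varepsilon\zeta^C\|\varphi\|_{L^2})\big].$$
The field $Z$ is nearly constant over $n^{1/4}$ sites. So before $\mathfrak t'$,
$$\frac d{dt}\langle\mathsf M(\varphi)\rangle_t=2\chi D\beta^2\int_{\mathbb T}(Z^n_t)^2\varphi^2+o(1)\|Z^n_t\|_\infty^2\|\varphi\|_{L^2}^2 .\tag{20}$$

### Tightness and identification

Let $\mathsf K$ be the Fejér kernel of degree $\lfloor\zeta\rfloor$, and put $Z_t^\circ(y)=\mathcal Z_t(\mathsf K(y-\cdot))$. On good configurations, $\|Z^\circ_t-Z^n_t\|_\infty\le\zeta^{-1/3}\|Z^n_t\|_\infty$. Let $p_t$ be the kernel of $e^{tD\Delta}$ on $\mathbb T$. Solving (19) mode by mode gives, for $t<\mathfrak t'$,
$$Z_t^\circ=p_t*Z_0^\circ+\mathcal M_t+O(\zeta^{-5}),\qquad\mathcal M_t(y)=\int_0^{t\wedge\mathfrak t'}d\mathsf M_{t'}\big(p_{t-t'}*\mathsf K(y-\cdot)\big).\tag{21}$$

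The jumps of $\mathcal M$ are at most $n^{-1}$. A space-time increment of size $\delta$ of $p_u$ has squared $L^2$ norm at most $C\delta^{1/4}u^{-3/4}$. Take $q=32$. By (20) and the Burkholder and Hölder inequalities, for $t_1,t_2\le t$,
$$\mathbb E|\mathcal M_{t_1}(y_1)-\mathcal M_{t_2}(y_2)|^q\le C(|t_1-t_2|+|y_1-y_2|)^{4}\,\mathbb E\int_0^{t\wedge\mathfrak t'}\|Z^n_{t'}\|_\infty^q\,dt'+Cn^{-q}.$$
Apply Kolmogorov chaining down to mesh $n^{-3}$. The total jump rate is $O(n^3)$, so the oscillation below that mesh tends to zero in $L^q$.

Together with (21) and Gronwall's lemma, this gives $\mathbb E\sup_{t<\mathfrak t'}\|Z^n_t\|_\infty^q\le C$. A single jump changes $Z^n$ by a factor $1+O(\varepsilon)$, so $\mathbb P(\mathfrak t'<T)\to0$. The same chaining shows that $Z^n$ is tight in $D([0,T];C(\mathbb T))$, with continuous limit points.

The moment bound lets us pass to the limit in (19) and (20). Every limit point solves the martingale problem for
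$$\partial_tZ=D\,\partial_y^2Z+\frac\lambda D\sqrt{2\chi D}\,Z\dot{\mathcal W},\qquad Z_0=e^{\lambda H_0/D}.$$
This solution is unique in law, continuous and strictly positive. Hence $H^n=\beta^{-1}\log Z^n$ converges to $(D/\lambda)\log Z$, which is the Cole–Hopf solution. ∎

## References

1. M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).
2. L. Bertini, G. Giacomin, *Stochastic Burgers and KPZ equations from particle systems*, Comm. Math. Phys. 183 (1997).
3. A. Dembo, L.-C. Tsai, *Weakly asymmetric non-simple exclusion process and the Kardar–Parisi–Zhang equation*, Comm. Math. Phys. 341 (2016).
4. T. Funaki, *Equilibrium fluctuations for lattice gas*, in Itô's Stochastic Calculus and Probability Theory, Springer, 1996.
5. T. Funaki, C. Gu, H. Wang, *Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process*, arXiv:2404.12234.
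6. P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).
7. P. Gonçalves, M. Jara, S. Sethuraman, *A stochastic Burgers equation from a class of microscopic interactions*, Ann. Probab. 43 (2015).
8. C. Gu, L. Yang, *Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes*, arXiv:2509.20797.
9. M. Gubinelli, N. Perkowski, *Energy solutions of KPZ are unique*, J. Amer. Math. Soc. 31 (2018).
10. E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, *Relaxation to equilibrium of conservative dynamics I: zero-range processes*, Ann. Probab. 27 (1999).
11. C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).
12. C. Mueller, *On the support of solutions to the heat equation with noise*, Stochastics Stochastics Rep. 37 (1991).
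13. J. Quastel, *Diffusion of color in the simple exclusion process*, Comm. Pure Appl. Math. 45 (1992).
14. J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180, Springer, 1986.
15. K. Yang, *Kardar–Parisi–Zhang equation from long-range exclusion processes*, arXiv:2002.05176.
16. K. Yang, *KPZ equation from ASEP plus general speed-change drift*, arXiv:2409.10513.
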